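\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\def\cbar{\widehat{\mathbb C}}
\def\wt{\widetilde}
\def\G{\Gamma}
\def\g{\gamma}
\def\Om{\Omega}
\def\sm{\setminus}
\def\TTT{{\mathcal T}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title{Wandering continua of post-critically finite\\ rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the wandering continua of post-critically finite rational maps. Either some forward image of the continuum is a Jordan curve, or the map is a flexible Latt\`es map and the continuum is a flat segment. This proves a conjecture of Cui, Peng and Tan. In particular every wandering continuum is an arc or a Jordan curve, and one exists if and only if the map has a Cantor multicurve. Along the way we show that, outside the Latt\`es family, a measured lamination dominated by its own pullback is a weighted multicurve.
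\end{abstract}

\section{Introduction}

A rational map has no wandering Fatou domain, but its Julia set may contain a continuum whose forward images are pairwise disjoint. One would like to know which continua can wander, and under which maps.

For polynomials the question is tied to local connectivity. If the Julia set is connected and no cycle is irrationally indifferent, then wandering continua are absent exactly when the Julia set is locally connected \cite{BL,Ki}. Disconnected Julia sets of rational maps can have wandering Jordan curves as components \cite{Mc1}. For geometrically finite maps these are the only non-degenerate wandering components \cite{PT}.

A post-critically finite rational map has a connected and locally connected Julia set. Nevertheless two families of wandering continua are known. Cui, Peng and Tan \cite{CPT} showed that a Cantor multicurve produces wandering Jordan curves, and that every wandering continuum which separates the sphere is such a curve. The second family consists of flat segments of irrational slope for flexible Latt\`es maps. They conjectured that there are no further examples \cite[\S8.5]{CPT}. Cui and Gao \cite{CG} proved this for Latt\`es maps, using the translations of the torus. To our knowledge the general case was open, even for maps with three post-critical points.

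We prove the conjecture. The difficulty is that a non-separating continuum carries no homotopy class. Its forward images become long, but they need not run side by side, since one of them can avoid another by a long detour. We measure instead the cost of crossing the orbit when the size of detours is limited. Normalized costs converge to a measured lamination which is dominated by its pullback. A rigidity theorem shows that this lamination is a multicurve. A comparison of twisting numbers then shows that the orbit cannot cross some periodic curve, which lets us pass to a map with fewer post-critical points.

\vskip 0.24cm
{\bf Statements}. Let $f$ be a post-critically finite rational map with $\deg f\ge2$, post-critical set $P$ and Julia set $J_f$. Put $X=\cbar\sm P$. A Jordan curve in $X$ is {\bf essential} if each side contains at least two points of $P$. A {\bf multicurve} $\G$ is a non-empty finite family of disjoint, pairwise non-homotopic essential curves. It is {\bf stable} if every essential component of $f^{-1}(\G)$ is homotopic to a curve of $\G$. It is {\bf pre-stable} if every curve of $\G$ is homotopic to a component of $f^{-1}(\G)$, and {\bf completely stable} if both conditions hold.

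Put $\G_0=\G$, and let $\G_{n+1}$ consist of the components of $f^{-1}(\G_n)$ homotopic to curves of $\G$. Following \cite{CPT}, we call $\G$ a {\bf Cantor multicurve} if, for each $\g\in\G$, the number of curves of $\G_n$ homotopic to $\g$ tends to infinity.

\begin{definition}
A {\bf wandering continuum} is a compact connected set $K\subset J_f$, with more than one point, whose images $f^n(K)$, $n\ge0$, are pairwise disjoint. It is {\bf always full} if $\cbar\sm f^n(K)$ is connected for all $n$.
\end{definition}

A short subarc of a wandering Jordan curve is full but not always full. The conjecture is therefore read, as in \cite{CG}, as a statement about always full continua.

\begin{theorem}\label{main}{\bf (classification)}
Let $K$ be a wandering continuum of a post-critically finite rational map $f$. Then exactly one of the following holds.\\
\indent (1) For all large $n$ the set $f^n(K)$ is a Jordan curve, and the homotopy classes of these curves form a Cantor multicurve.\\
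\indent (2) The map $f$ is a flexible Latt\`es map, and $K$ is a segment of an infinite geodesic of its flat metric.
\end{theorem}

This removes the hypothesis of non-simple connectivity from \cite[Theorem 1.2]{CPT}.

\begin{corollary}\label{iff}{\bf (existence and shape)}
A post-critically finite rational map has a wandering continuum if and only if it has a Cantor multicurve. Every wandering continuum is an arc or a Jordan curve.
\end{corollary}

Measured laminations on $X$ are assumed to have compact support, and $i(\cdot,\cdot)$ denotes the geometric intersection number. We call $f$ a {\bf $(2,2,2,2)$-map} if its orbifold has this signature. Such a map is a Latt\`es map.

\begin{theorem}\label{rigid}{\bf (rigidity of laminations)}
Let $\nu$ be a non-zero measured lamination on $X$ such that
\begin{equation}\label{sub}
i(\eta,\nu)\le i(f\circ\eta,\nu)\quad\text{for every closed curve $\eta$ in $f^{-1}(X)$.}
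\end{equation}
Then $\nu$ is a weighted multicurve, or $f$ is a $(2,2,2,2)$-map.
\end{theorem}

In the language of Kahn and Park \cite{KP}, condition \eqref{sub} says that the pullback of $\nu$ dominates $\nu$ after the extra punctures are forgotten. They show that certain invariant measures on the space of laminations give no mass to laminations with recurrent Teichm\"uller rays. Theorem \ref{rigid} needs no recurrence. Its proof applies the pole count of \cite{DH} to degenerate limits of quadratic differentials, in the spirit of \cite{HSS} and of the strategy proposed in \cite{BDP}.

\vskip 0.24cm
{\bf Outline of the paper}. In \S2 we lift a minimal counterexample to the universal cover and derive its basic properties. Theorem \ref{rigid} is proved in \S3, independently of the rest. In \S4 we pass from a wandering continuum to a lamination. In \S5 we exclude the case of closed leaves. Theorem \ref{main} and Corollary \ref{iff} are proved in \S6.

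\section{Lifts and reductions}

\subsection{Known results}

We use the following results. A curve is {\bf periodic} if it is essential and homotopic to a component of one of its iterated preimages.

(K1) \cite[Theorems 1.1 and 1.2]{CPT}. A wandering continuum which is not always full satisfies Theorem \ref{main}(1). A map with a Cantor multicurve has wandering Jordan curves.

(K2) \cite[Theorem 1.1 and \S2]{CG}. An always full wandering continuum of a Latt\`es map satisfies Theorem \ref{main}(2). Flexible Latt\`es maps have Cantor multicurves.

(K3) \cite{DH}, \cite[Appendix B]{Mc2}. A rational map has no Levy cycle: a periodic curve returns with degree at least $2$. The transition matrix of a multicurve has $(\g,\beta)$ entry $\sum 1/\deg(f:\alpha\to\beta)$, summed over the components $\alpha$ of $f^{-1}(\beta)$ homotopic to $\g$. Unless $f$ is a $(2,2,2,2)$-map, its spectral radius is less than $1$.

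(K4) \cite[Lemma 2.2]{CPT}, \cite[Theorem 1.1]{CYY}. The essential iterated preimages of a pre-stable multicurve form a completely stable multicurve. Let $\G$ be completely stable. Each component $\Sigma$ of $X\sm\G$ is parallel to a unique component of $f^{-1}(X\sm\G)$, that is, isotopic to it once inessential holes are filled. Suppose that this component maps onto $\Sigma$. Collapsing the complementary disks to points then gives a marked branched covering, which is Thurston equivalent to a marked rational map $(\hat f,Q)$. The cycles of $Q$ coming from $\partial\Sigma$ are super-attracting.

\subsection{The universal cover}

In the rest of this section, and in \S\S4--5, we assume that $(f,K)$ is a {\bf minimal counterexample}. This means that $f$ is not a $(2,2,2,2)$-map, $K$ is an always full wandering continuum, and $\#P$ is as small as possible. Power maps have no wandering continua, so $\#P\ge3$. We may replace $f$ by an iterate and $K$ by a forward image. Since $K$ has no interior, we may also replace it by a subcontinuum.

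Put $K_n=f^n(K)$. These sets contain no preperiodic point, so each has a disk neighborhood in $X$, and $f:K_n\to K_{n+1}$ is a homeomorphism. Any two components of the sets $f^{-m}(K_n)$ are equal or disjoint.

Let $\pi:\wt X\to X$ be the universal cover, with deck group $G$. A {\bf strand} is a lift to $\wt X$ of a component of some $f^{-m}(K_n)$. Strands are compact and pairwise disjoint, and $G$ permutes them freely. Put
$$
\Psi_n=\{\psi:\wt X\to\wt X\text{ holomorphic}:\ f^n\circ\pi\circ\psi=\pi\}.
$$
Then $\Psi_0=G$, $\Psi_m\Psi_n=\Psi_{m+n}$, and $\Psi_n$ is a finite union of cosets $G\psi$. These maps send strands to strands. Choose lifts $\wt K_n$ of $K_n$ and $\psi_n\in\Psi_1$ with $\psi_n(\wt K_{n+1})=\wt K_n$.

Remove from $\cbar$ a forward invariant family of open B\"ottcher disks around the Fatou points of $P$. Call the remaining compact surface $Y$, and put $\wt Y=\pi^{-1}(Y)$. The orbifold metric lifts to a length metric $d$ on $\wt Y$. Every $\psi\in\Psi_1$ maps $\wt Y$ into itself and is $\lambda^{-1}$-Lipschitz, for a fixed $\lambda>1$ \cite[\S19]{Mi}. For each $n$, distinct lifts of $K_n$ are a definite distance apart. A lift of a Jordan curve in $Y\sm P$ is bounded or is a quasi-geodesic.

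A {\bf cusp} is an ideal point of $\wt X$ over a point of $P$. The cusps over Julia points belong to the completion of $\wt Y$, and the {\bf body} of such a cusp is the point itself. The body of any other cusp is the closure of the adjacent lift of a Fatou domain. Distances to a body are measured in the completion of $\wt Y$. A map $\psi\in\Psi_1$ sends a body to a body or to a set of uniformly bounded diameter.

Let $\G$ be a stable multicurve or the empty set. Its lifts are called {\bf lines}, and their complementary components are called {\bf regions}. The {\bf standard curves} are the curves of $\G$ together with one peripheral loop in $Y$ around each point of $P$.

\begin{lemma}\label{tracks}
Every iterated preimage of a standard curve is homotopic in $Y\sm P$, by a homotopy whose tracks have uniformly bounded length, to a point or to a standard curve traversed once.
\end{lemma}

\begin{proof}
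There are finitely many first preimages. Lift their homotopies and sum a geometric series.
\end{proof}

\begin{lemma}\label{annular}
For each $C$, there are only finitely many $n$ such that $\wt K_n$ lies within distance $C$ of a line or of a body.
\end{lemma}

\begin{proof}
Otherwise, for infinitely many $n$, the set $\wt K_n$ lies within bounded distance of a lift $\ell$ of a standard curve. The diameter of $\wt K_m$ tends to infinity. Fix $m$ for which it is very large, and take $n\gg m$.

Parametrize $\ell$ so that a generator $g'$ of its stabilizer acts by $t\mapsto t+1$. Let $\psi\in\Psi_{n-m}$ map $\wt K_n$ to $\wt K_m$. Then $\psi g'^D=g\psi$ for some $g\in G$, where $D$ is the degree of the corresponding preimage curve. By Lemma \ref{tracks}, $\psi\circ\ell$ sends intervals of length $D$ to sets of bounded diameter.

Since $\wt K_m$ is large, $g\ne1$, and $\wt K_n$ follows $\ell$ over a parameter range longer than $D$. Being connected, it passes within bounded distance of both $\ell(t)$ and $\ell(t+D)$ for some $t$. Hence $d(\wt K_m,g\wt K_m)=O(\lambda^{m-n})$. This is impossible for large $n$.
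\end{proof}

\subsection{Bounded crossing}

\begin{proposition}\label{crossing}
Let $\G$ be a completely stable multicurve. Then the number of lines separating two points of $\wt K_n$ is not bounded independently of $n$.
\end{proposition}

\begin{proof}
Assume that it is bounded.

{\bf Confinement to a region}. Choose $C'$ such that each line $\ell$ is homotopic, with tracks shorter than $C'$, to a lift $\ell^1$ of a component of $f^{-1}(\G)$. Choose $C$ with $\lambda(C-C')>C$. Say that $\ell$ {\it splits} two connected sets if they lie on opposite sides of $\ell$, at distance greater than $C$ from it.

If $\ell$ splits two connected subsets of $\wt K_n$, then one of the lines forming $\psi_n^{-1}(\ell^1)$ splits the corresponding subsets of $\wt K_{n+1}$. Indeed, a path between them crosses these lines an odd number of times, and all these lines are at distance greater than $C$ from both sets. Different lines $\ell$ give different lines in this way.

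For a subcontinuum $A\subset K$, let $\kappa(A)$ be the largest number of lines that split two of its points at some time. Choose $A$ with $\kappa=\kappa(A)$ minimal, and suppose $\kappa>0$. At some time, $\kappa$ lines split points $x,y\in A$. The same lines split a small continuum $A'\subset A$ containing $x$ from $y$.

At a later time, $\kappa$ lines still split $A'$ from $y$, and $\kappa$ further lines split two points $x',y'\in A'$. Each of the further lines splits $y$ from $x'$ or from $y'$. This gives $\kappa(A)>\kappa$, a contradiction. So, after replacing $K$ by $A$, no line splits two points of $\wt K_n$. It follows that $\wt K_n$ lies within distance $C$ of a single region $R_n$.

{\bf Periodicity}. The set $\psi_n(R_{n+1})$ lies within bounded distance of a region, a line or a body. By Lemma \ref{annular}, for large $n$ it is parallel to $R_n$. So the surface $\pi(R_{n+1})$ is determined by $\pi(R_n)$. After passing to an iterate and a forward image, and changing the lifts, we may assume that $R_n=R$ for all $n$. Put $\Sigma=\pi(R)$, and let $G_R$ be the stabilizer of $R$.

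{\bf Shadowing}. Let $(\hat f,Q)$ be given by (K4). Then $\#Q<\#P$, and $\hat f$ is not a $(2,2,2,2)$-map because it has a critical cycle. We transfer $K$ to $\hat f$ by homotopy shadowing (compare \cite{IS}).

Define $\hat Y$ for $(\hat f,Q)$ as $Y$ was defined for $f$, but remove disks only around the points of $Q$ which come from $\partial\Sigma$ or from Fatou points of $P$. These points form a forward invariant set containing all critical cycles of $\hat f$. So inverse branches still contract uniformly. The surfaces $\Sigma\cap Y$ and $\hat Y$ are homeomorphic, with matching punctures.

The Thurston equivalence identifies $G_R$ with the deck group for $\hat f$. It gives an equivariant quasi-isometry $\theta$ from the $C$-neighborhood of $R\cap\wt Y$ to the universal cover of $\hat Y\sm Q$. It also gives a bijection $\psi\mapsto\hat\psi$ from the inverse branches with $\psi(R)$ parallel to $R$ onto the inverse branches for $\hat f$. This bijection respects composition, and $\theta\psi_n$ is at uniformly bounded distance from $\hat\psi_n\theta$.

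For $z\in\wt K_0$, let $z_n\in\wt K_n$ be the corresponding points. The limit
$$
\hat z_n=\lim_{m\to\infty}\hat\psi_n\cdots\hat\psi_{m-1}\theta(z_m)
$$
exists in the completion. It lies within bounded distance of $\theta(z_n)$ and depends continuously on $z$. It is not a cusp. Otherwise the later points $z_m$ would stay near an orbit of cusps over Julia points of $P$, and contraction would make $z_n$ a cusp. So the $\hat z_n$ project to an $\hat f$-orbit in $\hat Y\sm Q$, which lies in $J_{\hat f}$.

Suppose that $\hat z_n$ and $\hat z'_m$ have the same projection. Write $\hat z_{n+s}=h_s\hat z'_{m+s}$ with $h_s\in G_R$. Then
$$
\psi_n\cdots\psi_{n+s-1}h_s=h_0\psi_m\cdots\psi_{m+s-1},
$$
because the corresponding branches for $\hat f$ agree at a point. The points $z_{n+s}$ and $h_sz'_{m+s}$ are a bounded distance apart, so $z_n=h_0z'_m$. This forces $n=m$ and $z=z'$.

Thus the sets $\{\hat z_n:z\in\wt K_0\}$ project to pairwise disjoint continua homeomorphic to $K$. They are full by Alexander duality. This contradicts the minimality of $\#P$.
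\end{proof}

The next lemma is a form of the reduction to Sierpi\'nski maps found in \cite{DHS,CGZ}.

\begin{lemma}\label{bodies}
Distinct bodies are disjoint, and hence a definite distance apart.
\end{lemma}

\begin{proof}
Suppose that two bodies meet. We first find an essential arc, with ends in $P$, made of one or two internal rays with a preperiodic landing point.

If a Julia point of $P$ lies on the boundary of a Fatou domain centered in $P$, take a ray landing there. Otherwise there are finitely many pairs of meeting bodies modulo $G$. Following the orbit of a common point, we get an infinite sequence of such pairs, each the image of the next under an element of $\Psi_1$. So some $\psi\in\Psi_p$, $p\ge1$, preserves both bodies of a pair. It has a fixed point in their intersection, and we take two rays landing there.

Rays landing at preperiodic points are preperiodic. So the forward images of our arc form a finite graph $\Xi$, and every $K_m$ misses every $\Xi_n=f^{-n}(\Xi)$. Let $\Lambda_n$ be the set of essential classes of boundary curves of a regular neighborhood of $\Xi_n$. Since $\Xi_n\subset\Xi_{n+1}$, all these curves are disjoint up to homotopy. Moreover $\Lambda_{n+1}$ consists of the essential preimages of $\Lambda_n$. The classes that occur for infinitely many $n$ therefore form a completely stable multicurve, or the empty set.

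In the first case each of these curves can be moved off $K_m$ by a homotopy with tracks bounded independently of $m$. This contradicts Proposition \ref{crossing}. In the second case, for some $n$, each face of the component of $\Xi_n$ containing our arc has at most one point of $P$. Then every $\wt K_m$ lies within bounded distance of a body, contrary to Lemma \ref{annular}.
\end{proof}

\subsection{The star distance}

Fix an ideal triangulation of $X$ whose edges meet $Y$ in arcs of finite length, and lift it to $\wt X$. The {\bf star} of a cusp is the interior of the union of the triangles at that cusp. Let $\delta(x,y)$ be the least number of stars in a chain from $x$ to $y$ in which consecutive stars intersect. Put $U_s(A)=\{x:\delta(x,A)\le s\}$.

The function $\delta$ is $G$-invariant and satisfies the triangle inequality. We have $\delta\le Cd+C$ on $\wt Y$. Bodies have bounded $\delta$-diameter, and lifts of essential curves are quasi-geodesics for $\delta$. If $A$ is connected, then $U_s(A)$ is a simply connected domain, because the dual graph of the triangulation is a tree.

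The following contraction corresponds to the expansion of the quotient of a Sierpi\'nski map \cite{GHMZ}.

\begin{lemma}\label{contract}
The $\delta$-diameter of $\wt K_n$ tends to infinity. After replacing $f$ by an iterate, there is an integer $C_1\ge1$ such that
$$
\delta(\psi x,\psi y)\le\tfrac12\delta(x,y)+C_1\quad\text{for all }\psi\in\Psi_1.
$$
\end{lemma}

\begin{proof}
Let $E\subset\wt Y$ have $\delta$-diameter at most $m$. We claim that, for some $n$ depending only on $m$, each $\psi\in\Psi_n$ maps $E$ into the $C_0$-neighborhood of one body. Here $C_0$ does not depend on $m$.

Let $\varepsilon$ be a lower bound for the distance between distinct bodies. Two points $x,y\in E$ are linked by a chain of at most $m$ bodies with gaps of bounded size. Apply the factors of $\psi$ one at a time. Call a member of the chain {\it alive} as long as its image is a body. Afterwards its image has bounded diameter and shrinks exponentially.

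Take $n=(m+1)b$. In one of the $m+1$ blocks of $b$ steps, no member dies. If $b$ is large, then at the end of this block the gaps and the dead members have total size less than $\varepsilon/3$, so the living members coincide. Thus $\psi x$ and $\psi y$ are within $\varepsilon/3$ of each other, or of the image of a single body. At most one body is that close to $\psi x$, and dead images have bounded diameter. The claim follows.

The first assertion now follows from Lemma \ref{annular}. A point outside $\wt Y$ can be moved into $\wt Y$ within its body. So the claim also gives $\delta(\psi x,\psi y)\le C\lceil\delta(x,y)/m\rceil$ on $\wt X$, with $C$ independent of $m$. Take $m\ge2C$.
\end{proof}

\begin{lemma}\label{barrier}
Let $\ell$ be a lift of a periodic curve, and let $s\ge1$. Then the connected subsets of strands that lie in $U_s(\ell)$ have uniformly bounded $\delta$-diameter.
\end{lemma}

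\begin{proof}
Suppose there is a sequence $E_j$ of such sets with diameters tending to infinity, and call it a {\it barrier} for the curve. Pulling back a barrier gives a barrier for each essential preimage. By (K4), some iterate of $f$ has a completely stable multicurve all of whose curves have barriers.

Let $(E_j)$ be a barrier in $U_s(\ell)$. Suppose that a strand $L$ has points outside $U_s(\ell)$ on both sides of $\ell$. Join these points to the ideal boundary by rays outside $U_s(\ell)$. Together with $L$, the rays separate the two ends of $U_s(\ell)$. For large $j$, some translate of $E_j$ along $\ell$ has points in both ends. It then meets $L$, and so is contained in $L$. This is absurd, since $L$ is compact.

So no strand has points that are $\delta$-far from a line on both of its sides. A star meets only boundedly many of the lines separating two given points. Hence the number of lines separating two points of a strand is bounded, contrary to Proposition \ref{crossing}.
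\end{proof}

\section{Rigidity of laminations}

We prove Theorem \ref{rigid} in this section. Here $f$ is any post-critically finite rational map, and $\nu$ satisfies \eqref{sub} and is not a weighted multicurve. Note that \eqref{sub} also holds for the iterates of $f$.

\subsection{Limits of flat spheres}

By \cite{HM}, there is an integrable holomorphic quadratic differential $q$ on $X$ with vertical foliation $\nu$. Let $\nu'$ be its horizontal foliation. For $t\ge0$, multiply horizontal lengths by $e^t$ and vertical lengths by $e^{-t}$. Call the resulting flat sphere $X_t$, and let $X_t^n$ be its pullback by $f^n$. The area does not depend on $t$.

Flat geodesics minimize horizontal and vertical variation simultaneously. So a closed curve $\eta$ has representatives in $X_t$ whose two variations are arbitrarily close to $e^ti(\eta,\nu)$ and $e^{-t}i(\eta,\nu')$. The flat spheres $X_0^n$ and $X_0$ are bi-Lipschitz by a map isotopic to the identity rel $P$. Together with \eqref{sub}, this gives
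\begin{equation}\label{lip}
e^ti(\eta,\nu)+e^{-t}i(\eta,\nu')\le C_n\cdot(\text{length of $\eta$ in $X^n_t$})
\end{equation}
for all $t\ge0$ and all closed curves $\eta$ in $f^{-n}(X)$.

The lamination $\nu$ has a minimal component which is not a closed leaf. The first return map to a short horizontal segment cuts this component into boundedly many rectangles. One of them has definite area, and it becomes a square at some large time. So there are $t_k\to\infty$ such that $X_{t_k}$ contains an embedded square of definite size which misses $P$. From now on we pass to subsequences freely.

We may assume that the conformal structures converge in the Deligne--Mumford compactification. Let $\Lambda_k$ be the pinched multicurve, possibly empty. Its flat length tends to zero. Each component $T$ of the limit is a punctured sphere and corresponds to a component $W$ of $X\sm\Lambda_k$. In suitable M\"obius coordinates the differentials converge on $T$ to a differential $q_T$, with at most simple poles at the punctures.

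Call $T$ {\bf heavy} if $q_T\ne0$. A heavy component has at least four poles.

Some component is heavy. Otherwise, by the maximum principle in the collars and cusps, every point of $X_{t_k}$ would lie on a homotopically non-trivial loop of length tending to zero. This fails at the center of the square.

\begin{lemma}\label{miss}
Let $T$ be heavy. Consider finitely many sequences of closed curves $\eta_k\subset X$ whose lengths in $X_{t_k}$ are bounded and whose horizontal variations tend to zero. Then, along a subsequence, some closed curve essential in $W$ misses all of them. If the lengths tend to zero, then the $\eta_k$ can be homotoped out of $W$.
\end{lemma}

\begin{proof}
In the coordinate of $T$, the curves subconverge to loops in the compact flat sphere $\overline T$. These loops have no horizontal variation, so almost every vertical leaf misses them.

Take such a leaf which is closed, or which returns arbitrarily close to its starting point with the same direction. In the second case, close it by a short horizontal segment missing the limit loops. The resulting curve can be made transverse to the horizontal foliation, so it is neither null-homotopic nor peripheral. It misses the $\eta_k$ for large $k$.

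If the lengths tend to zero, the limit loops are points, which gives the last assertion.
\end{proof}

\subsection{Counting poles}

Let $T$ be heavy and $n\ge1$. By \eqref{lip} and Lemma \ref{miss}, the curves of $f^{-n}(\Lambda_k)$ can be homotoped out of $W$ for large $k$. So $W$ is homotopic in $X$ into a component $W^n$ of $f^{-n}(X\sm\Lambda_k)$. This component is unique, since $W$ has at least four boundary components or punctures.

The surfaces $W^n$ converge to a finite cover $T^n$ of a component of the limit, carrying the pulled-back differential $q_{T^n}$. The punctures of $T^n$ correspond to the {\bf holes} of $W^n$, that is, to the components of $\cbar\sm W^n$.

\begin{lemma}\label{poles}
The differential $q_{T^n}$ is non-zero and has at most $\#P$ poles.
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{survive}
e^{t_k}i(\eta,\nu)\not\to0\quad\text{for some closed curve $\eta$ in $T^n$.}
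\end{equation}
Draw a Jordan curve through the punctures of $T^n$, and take the simple closed curves surrounding sets of consecutive punctures. They still fill $W^n$ after the holes disjoint from $P$ are filled in. If \eqref{survive} failed, then \eqref{lip} and Lemma \ref{miss} would give a curve essential in $W$, hence in $W^n$, which misses representatives of all of them. This proves the claim. By \eqref{lip}, it implies $q_{T^n}\ne0$.

For $x,y$ in the universal cover $\wt X$, let $\rho(x,y)$ be the infimum of the horizontal variations, for $(f^n)^*q$, of paths from $x$ to $y$. These paths may pass over $f^{-n}(P)\sm P$. By \eqref{sub}, we have $i(\eta,\nu)\le\rho(x,hx)$ when $h$ is a deck transformation representing $\eta$.

For a horizontal segment $\sigma$, let $\rho(\sigma)$ be the $\rho$-distance between the ends of a lift. It is at most $|\sigma|$, and it does not change when $\sigma$ slides along vertical leaves. Lipschitz paths in a metric space are metrically differentiable almost everywhere \cite{Kir}. So for almost every point $z$ there is a number $\varphi(z)$ such that
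$$
\rho(\sigma)=\varphi(z)|\sigma|+o(r)\qquad(r\to0),
$$
uniformly over the subsegments $\sigma$ of the horizontal segment of radius $r$ about $z$.

Horizontal segments of bounded length in $X^n_{t_k}$ have original length $O(e^{-t_k})$, and the area measure is unchanged. Hence the equicontinuous functions $e^{t_k}\rho$ subconverge to a function $\rho_\infty$ on horizontal segments of $T^n$, with the following property. The ratio $\rho_\infty(\sigma)/|\sigma|$ is the same for all subsegments of almost every horizontal segment, and so of every one. The ratio is also invariant under vertical sliding. It is therefore a constant $\varphi$.

Suppose that $q_{T^n}$ has a pole at a puncture whose hole misses $P$. Near the pole, take a horizontal segment $\sigma$ bisected by the vertical prong. A vertical segment joins its ends, and the two segments form a loop around the pole. This loop is null-homotopic in $X$, so $\rho_\infty(\sigma)=0$. Hence $\varphi=0$.

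Every closed curve in $T^n$ is homotopic to a finite chain of horizontal and vertical segments. So $\varphi=0$ contradicts \eqref{survive}. Thus the hole of each pole contains a point of $P$.
\end{proof}

\noindent{\it Proof of Theorem \ref{rigid}}. Sending $W$ to $f(W^1)$ defines a self-map of the finite set of heavy components. By the uniqueness of $W^n$, its $n$-th iterate sends $W$ to $f^n(W^n)$. After replacing $f$ by an iterate, we may choose $T$ with $f(W^1)=W$. Lifting homotopies then shows that $f(W^{n+1})=W^n$ and that $W^n$ is homotopic into $W^{n+1}$. For each $n$, these statements hold when $k$ is large.

We may assume that, for each $n$, the partition of $P$ by the holes of $W^n$ is eventually independent of $k$. These partitions become finer as $n$ increases, so they are constant for $n\ge n_0$. The surfaces $W^n$, $n\ge n_0$, then have the same essential boundary curves up to homotopy.

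By Lemma \ref{poles}, each $q_{T^n}$ has at most $\#P-4$ zeros, counted with multiplicity. A point of order $j\ge-1$ pulls back, under local degree $D$, to a point of order $D(j+2)-2$.

Suppose that there is an essential boundary curve. Essential boundary curves of $W^{n+1}$ map to essential boundary curves of $W^n$. Since there is no Levy cycle, the degree of $f^n$ on such a curve of $W^n$ tends to infinity. This gives zeros of unbounded order, a contradiction.

So every hole of $W^{n_0}$ contains at most one point of $P$. Then $f^{-n}(W^{n_0})$ is connected. The cover $T^{n_0+n}\to T^{n_0}$ has degree $(\deg f)^n$, and its local degrees over the hole of $p\in P$ are those of $f^n$ over $p$. A zero at any level would produce unboundedly many zeros at higher levels. So there are no zeros, and $q_{T^{n_0}}$ has exactly four poles.

Consequently all local degrees of all iterates are at most $2$, and their critical values lie in the holes of these four poles. The orbifold of $f$ has non-positive Euler characteristic, so its signature is $(2,2,2,2)$. \qed

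\section{From a wandering continuum to a lamination}

We return to the minimal counterexample, with $f$ as in Lemma \ref{contract}.

\subsection{Windows}

Fix $o\in\wt X$ and put $r=4C_1+1$. For a connected set $A\subset\wt X$, the {\bf window} $\Om_i(A)$ is the component containing $A$ of
$$
\bigcap_{\psi\in\Psi_i}\psi^{-1}\big(U_r(\psi A)\big).
$$
The intersection is finite, since each term depends only on the coset $G\psi$. By the maximum principle, $\Om_i(A)$ is a simply connected domain. It increases with $A$. Lemma \ref{contract} gives the following properties.

(W1) For $h\in G$ and $\psi\in\Psi_1$,
$$
h\Om_i(A)=\Om_i(hA),\qquad \psi\Om_{i+1}(A)\subset\Om_i(\psi A),\qquad \Om_i(A)\subset\Om_{i+1}(A).
$$

(W2) If $A$ is $\delta$-bounded and $o'\in\wt X$, then $\Om_i(A)\subset\Om_{i+1}(o')$ for all large $i$.

For (W2), note that $\psi(A\cup\{o'\})$ has $\delta$-diameter at most $2C_1+1$ when $\psi\in\Psi_i$ and $i$ is large. We also put
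$$
\delta_i(x,y)=\max_{\psi\in\Psi_i}\delta(\psi x,\psi y).
$$
This function is $G$-invariant and satisfies $\delta_{i+1}\le\delta_i/2+C_1$.

\subsection{The cost of a path}

Fix integers $n,S\ge0$. Call a path $\beta$ {\bf thin} if, for all $s\le S$ and $\psi\in\Psi_s$, the path $\psi\beta$ meets at most one lift of $K_n$. Let $\cost_S(\alpha)$ be the least number of thin subpaths into which $\alpha$ can be cut. The cost is $G$-invariant, increases with $S$, and satisfies
\begin{equation}\label{pull}
\cost_S(\psi\alpha)\le\cost_{S+1}(\alpha)\quad\text{for }\psi\in\Psi_1.
\end{equation}

Call the lifts of $K_n,\dots,K_{n+S}$ the {\bf active} strands. They form a locally finite family of disjoint compact sets. Whether a path is thin depends only on the set of active strands it meets, and a path meeting at most one is thin.

For a fixed path of finite length in $\wt Y$, the cost is bounded as $S\to\infty$. Indeed, its deep pullbacks are shorter than the distance between two lifts of $K_n$. The same holds for the edges of the triangulation.

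For a simply connected domain $\Om$, let $D_S(x,y;\Om)$ be the least cost of a path from $x$ to $y$ in $\Om$. We allow paths to end at, or pass through, a cusp whose star lies in $\Om$. This amounts to entering a small horoball which misses the active strands.

We need two facts about relatively closed subsets of $\Om$.

(T1) If a closed set separates two points, then so does a closed connected subset of it. This follows from the unicoherence of the plane.

(T2) Let $Z,Z'$ be disjoint closed connected sets, and let $V,V'$ be components of their complements. If $V\cap V'\ne\emptyset$ and $V\cup V'\ne\Om$, then $V$ and $V'$ are nested. Indeed, if $Z'$ misses $V$, then $V\subset V'$. Otherwise $Z'\subset V$, and the connected set $\Om\sm V$ misses $V'$.

The next lemma is a bottleneck property in the sense of \cite{Ma}. We write $D=D_S(\cdot,\cdot;\Om)$, and $O(1)$ denotes an absolute constant.

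\begin{lemma}\label{neck}
(a) Let $2\le t\le D(x,y)-2$. Then there is a closed connected set $Z\subset\Om$, contained in one active strand, which separates $x$ from $y$. For $z\in Z$ we have $D(x,z)=t+O(1)$ and $D(z,y)=D(x,y)-t+O(1)$.\\
\indent (b) There is an absolute constant $c_0$ with the following property. If
$$
D(a,e)+D(b,c)>D(a,b)+D(c,e)+c_0,
$$
then there is such a set $Z$ with $a,b$ in one component of $\Om\sm Z$ and $c,e$ in another. In this case $D(a,c)+D(b,e)=D(a,e)+D(b,c)+O(1)$.
\end{lemma}

\begin{proof}
(a) The function $D(x,\cdot)$ is locally constant off the active strands, and it changes by at most $1$ near any point. So the boundary of $\{D(x,\cdot)\le t\}$ lies in the active strands and separates $x$ from $y$. Apply (T1) to get $Z$. Being connected, $Z$ lies in one strand. Any two of its points are joined by a thin path close to $Z$. Every path from $x$ to $y$ meets $Z$, and the estimates follow.

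(b) Put $(u|v)_a=\frac12\big(D(a,u)+D(a,v)-D(u,v)\big)$. The hypothesis says that $(c|e)_a-(b|c)_a>c_0/2$. Apply (a) to $a$ and $c$, with $t$ midway between these two products, and take $z\in Z$.

If $b$ were not in the component of $a$, then $D(a,b)=t+D(z,b)+O(1)$. This gives $(b|c)_a\ge t-O(1)$, which is false for large $c_0$. In the same way, $e$ lies in the component of $c$. Both sums in the last assertion then equal the sum of the four distances to $z$, up to $O(1)$.
\end{proof}

Thus $D$ satisfies the four-point condition of a tree up to $O(1)$. Let $a,b,c,e$ be cusps in cyclic order. Paths from $a$ to $c$ and from $b$ to $e$ must meet, so no set $Z$ can split these two pairs. Therefore
\begin{equation}\label{ptolemy}
D(a,c)+D(b,e)=\max\{D(a,b)+D(c,e),\ D(a,e)+D(b,c)\}+O(1).
\end{equation}

\subsection{Passing to the limit}

Choose representatives of the $G$-orbits of edges. For an edge $e$, write $D_S(e;\Om)$ for the least cost between its ends. For large $k$, the window $\Om_k(o)$ contains the stars of the ends of all representatives. Put
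$$
M_k=\max_e\ \sup_S\ D_S(e;\Om_k(o))<\infty.
$$

\begin{lemma}\label{large}
For each large $k$ we can choose $n=n_k$ so that $M_k\ge k$.
\end{lemma}

\begin{proof}
The preimage of the triangulation under $f^k$ is connected. So the ends of each representative are joined by a finite chain of arcs $\psi(e')$, with $\psi\in\Psi_k$ and $e'$ a representative. By \eqref{pull} and (W1), there are a $\delta$-ball $U$ and a constant $C$, both independent of $n$, such that $D_0(e;U)\le CM_k$ for all $e$.

By Lemma \ref{contract}, for large $n$ the strand $\wt K_n$ has two points at very large $\delta$-distance. Many edges separating these points are $\delta$-far from both, and many of those lie in one orbit. Translate them to its representative $e$. We obtain many distinct lifts of $K_n$, each joining two points outside $U$ on opposite sides of $e$. Every path in $U$ between the ends of $e$ meets all these lifts. Hence $\max_eD_0(e;U)\to\infty$ as $n\to\infty$.
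\end{proof}

From now on, costs at index $k$ are defined using $n_k$. Let $\mathcal V$ be the countable set of cusps and their images under all the $\Psi_s$. List the quadruples $(x,y,l,A)$, where $x,y\in\mathcal V$, $l\ge0$ and $A$ is a $\delta$-ball about $o$.

Choose $S_k$ so large that, for $S\ge S_k$, the costs defining $M_k$ no longer depend on $S$. Require the same of the costs $D_S(x,y;\Om_{k+l}(A))$ for the first $k$ quadruples. This is possible because each of them is infinite for all $S$, or is a bounded increasing sequence of integers.

All limits in $k$ are taken along a fixed non-principal ultrafilter. Define
\begin{equation}\label{rho}
\rho_l(x,y)=\inf_A\ \lim_k\ \frac{D_{S_k}(x,y;\Om_{k+l}(A))}{M_k},
\end{equation}
where $A$ runs over the $\delta$-balls. The same formula makes sense when $x$ and $y$ are points depending on $k$. It defines a $G$-invariant pseudo-distance, possibly infinite, which decreases with $l$.

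\begin{proposition}\label{limit}
There are non-zero measured laminations $\nu_l$ on $X$ such that, on cusps, $\rho_l$ is the distance in the tree dual to $\nu_l$. For closed curves $\eta$ in $f^{-1}(X)$,
$$
i(\eta,\nu_l)\le i(f\circ\eta,\nu_{l+1})\le i(f\circ\eta,\nu_l).
$$
\end{proposition}

\begin{proof}
We have $\rho_l\le1$ on edges. By \eqref{pull}, (W1) and the choice of $S_k$,
\begin{equation}\label{rhopull}
\rho_l(\psi x,\psi y)\le\rho_{l+1}(x,y)\quad\text{for }x,y\in\mathcal V,\ \psi\in\Psi_1.
\end{equation}
In particular $\rho_l$ is finite on $\mathcal V$.

Join the ends of each representative edge by a chain of at most $C_l$ arcs $\psi(e')$, with $\psi\in\Psi_{l+1}$. For each fixed $A$ and large $k$, these maps send $\Om_{k+l}(A)$ into $\Om_k(o)$. Hence $1\le C_l\max_e\rho_l(e)$, and $\rho_l\ne0$.

The values of $\rho_l$ on edges satisfy the triangle inequalities. They are therefore the normal coordinates of a measured lamination $\nu_l$, together with possible peripheral leaves. By \eqref{ptolemy}, $\rho_l$ satisfies the tropical Ptolemy relation exactly. This relation determines the distance between any two cusps from the values on edges, and the transverse measure obeys the same relation (compare \cite{FG}). So $\rho_l$ is the distance in the dual tree.

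We show that there are no peripheral leaves. Let $c$ be a cusp, $g$ a generator of its stabilizer, and $u$ an adjacent cusp. In \eqref{rho} we may use the $g$-invariant sets $A=U_s(\text{star of }c)$. A peripheral leaf at $c$ would make the product $(u|gu)_c$ large in the $g$-invariant window $\Om=\Om_{k+l}(A)$, for suitable $A$ and $k$.

Lemma \ref{neck}(b) then gives a set $Z$ and a component $V$ of $\Om\sm Z$ containing $u$ and $gu$ but not $c$. The sets $Z$ and $gZ$ lie in distinct strands. By (T2) we may assume $gV\subset V$, after replacing $g$ by $g^{-1}$ if necessary. Thus $g^su\in V$ for all $s\ge0$. But $Z$ is relatively compact in $\wt X$, so the edge from $c$ to $g^su$ misses $Z$ for large $s$. This is a contradiction. Hence $\nu_l\ne0$.

Finally, let $h\in G$ represent a closed curve $\eta$. Then
\begin{equation}\label{stable}
i(\eta,\nu_l)=\lim_{s\to\infty}\rho_l(x,h^sx)/s
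\end{equation}
for any $x$ at finite distance from the cusps. If $\eta\subset f^{-1}(X)$, then $\psi h'=h\psi$ for some $\psi\in\Psi_1$ and some $h'$ representing $f\circ\eta$. The stated inequalities follow from \eqref{rhopull} and \eqref{stable}.
\end{proof}

\section{Closed leaves}

By Theorem \ref{rigid}, each $\nu_l$ is a weighted multicurve. We derive a contradiction from this. Lemma \ref{barrier} will force the strands to cross each closed leaf while twisting many times around it, and (K3) will show that pullback reduces the twisting.

Let $w_l(\g)$ be the weight of $\g$ in $\nu_l$. It decreases with $l$, so the supports are eventually constant. Discard finitely many $l$ and renumber, so that all $\nu_l$ have the same support $\G_0$. Then $\rho_l$ is defined by the windows $\Om_{i+l}$, where $i-k$ is a constant. Put $w=\max_\g w_0(\g)$ and $M=M_k$.

Every closed curve in $f^{-1}(X\sm\G_0)$ has zero intersection with $\nu_0$, so $\G_0$ is pre-stable. Let $\G$ be the completely stable multicurve it generates. In this section, lines and regions are those of $\G_0$.

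Fix a large integer $N$. By (K3), choose $p$ such that all row sums of the transition matrix of $\G$ for $f^p$ are less than $1/(4N)$. We use $\cost_{S_k+p}$ until we pull back by $f^p$, and the smaller $\cost_{S_k}$ afterwards.

Points and paths now depend on $k$. The word {\it bounded} means bounded, for large $k$, by a constant independent of $k$, $N$ and $p$. Put $\delta^*=\delta_{i+3+\#\G}$. A connected set is {\bf short} if its $\delta^*$-diameter is bounded. A path is {\bf light} if its cost is $o(M)$.

Translates and pullbacks of short sets are short. A short set meeting $\Om_{i+2}(o)$ lies in $\Om_{i+J}(o)$ for some bounded $J$.

\subsection{Tubes and centers}

Choose one line $\ell$ over each $\g\in\G_0$. Let $g$ generate its stabilizer, and let $R,R'$ be the adjacent regions. The {\bf tube} $\TTT=\Om_{i+3}(\ell)$ is simply connected and $g$-invariant. By (W2), it contains $\Om_{i+2}(o)$.

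\begin{lemma}\label{short}
Every connected subset $Z$ of a strand with $Z\subset\TTT$ is short.
\end{lemma}

\begin{proof}
Follow $Z$ and $\ell$ along an inverse branch of depth $i+3+\#\G$, and consider the last $\#\G+1$ levels. At each of them, the image of $Z$ lies in the $r$-neighborhood of the image of $\ell$.

If one of these images of $\ell$ lies over an inessential curve, it is $\delta$-bounded by Lemma \ref{tracks}. Otherwise two of them lie over homotopic curves of $\G$, and this curve is periodic. Then Lemmas \ref{tracks} and \ref{barrier} bound the $\delta$-diameter of the image of $Z$ at that level. In both cases the remaining pullbacks keep the diameter bounded.
\end{proof}

\begin{lemma}\label{centers}
Each region $R$ has a {\bf center} $x_R$ with the following properties, all paths being in $\Om_{i+1}(o)$. The center is joined to a cusp at cost $O(M)$. For each $h\in G$, a light path joins $hx_R$ to $x_{hR}$. Centers of adjacent regions are joined at cost at most $(w+o(1))M$.
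\end{lemma}

\begin{proof}
The regions are the vertices of the tree dual to $\nu_0$, and each vertex lies on a segment between two cusps. Choose balls $A_k$ about $o$ with radii tending slowly to infinity, and let $A_k'$ be the balls of twice the radius. If the growth is slow enough, then $\Om_i(A_k')\subset\Om_{i+1}(o)$. Moreover the normalized costs between cusps converge to $\rho_0$ in both $\Om_i(A_k)$ and $\Om_i(A'_k)$.

Let $x_R$ be the point at the appropriate cost along a minimizing path in $\Om_i(A_k)$. Any fixed translate of this path lies in $\Om_i(A'_k)$ for large $k$, and is asymptotically minimizing there. By the four-point condition, points on such paths have asymptotically the same mutual distances as the corresponding points of the tree.
\end{proof}

\begin{lemma}\label{lower}
Let $x,y$ be at finite $\rho_2$-distance from the cusps. Suppose that light paths in $\Om_{i+2}(o)$ join $x$ to $hx$ and $y$ to $h'y$, for some $h\in G_R\sm\langle g\rangle$ and $h'\in G_{R'}\sm\langle g\rangle$. Then for $J\ge2$, every path from $x$ to $y$ in $\Om_{i+J}(o)$ costs at least $(w_J(\g)-o(1))M$.
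\end{lemma}

\begin{proof}
The element $hh'$ has translation length $2w_J(\g)$ in the tree dual to $\nu_J$. By \eqref{stable},
$$
2w_J(\g)\le\rho_J(x,hh'x)\le\rho_J(x,hx)+\rho_J(x,h'x)\le2\rho_J(x,y).\qedhere
$$
\end{proof}

\subsection{Twisting numbers}

\begin{lemma}\label{twist}
There are integers $a=a(\g)$, depending on $k$ and with $|a|\to\infty$, such that the following hold.\\
\indent (1) A light short path joins $x_R$ to $g^ax_{R'}$.\\
\indent (2) The distance $\delta^*(o,g^so)$ is bounded for $|s|<|a|$.\\
\indent (3) Suppose that a short path in $\TTT$, light for $\cost_{S_k}$, joins $z$ to $gz$. If $|b|\le|a|/(2N)$, then a short path with $\cost_{S_k}\le(w/N+o(1))M$ joins $z$ to $g^bz$.
\end{lemma}

\begin{proof}
Write $x=x_R$ and $y=x_{R'}$.

{\bf A separating set in the tube}. By Lemma \ref{short} there is a bounded $J\ge2$ with the following property. If a connected subset of a strand lies in $\TTT$ and meets $\Om_{i+2}(o)$, then its closure lies in $B=\Om_{i+J}(o)$.

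By Lemmas \ref{lower} and \ref{neck}(a), some closed connected set $Z_0\subset B$ in an active strand separates $x$ from $y$, at cost at least $w_J(\g)M/3$ from both. So $Z_0$ misses the light paths from $x$ to $gx$ and from $y$ to $gy$.

Let $\Om'$ be the component of $B\cap\TTT$ containing $\Om_{i+2}(o)$. It is simply connected. By (T1), some connected set $Z\subset Z_0\cap\Om'$, closed in $\Om'$, separates $x$ from $y$ in $\Om'$. This set meets $\Om_{i+2}(o)$, so by the choice of $J$ it is closed in $\TTT$. Apply Mayer--Vietoris to $\TTT=\Om'\cup(\TTT\sm Z)$. Since $H_1(\TTT)=0$, the set $Z$ separates $x$ from $y$ in $\TTT$.

{\bf Its translates}. Let $V$ be the component of $\TTT\sm Z$ containing $y$. Then $gy\in V\cap gV$ and $gx\notin V\cup gV$. By (T2) we may assume $gV\subset V$, after replacing $g$ by $g^{-1}$ if necessary. Then $gZ\subset V$.

A compact path in $\TTT$, translated by $g^s$, misses $Z$ when $|s|$ is large. Joining a point $z\in\TTT$ to $x$ and to $y$, we see that
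$$
\ind(z)=\max\{s:z\in g^sV\}
$$
is a well-defined integer, with $\ind(gz)=\ind(z)+1$. A path in $\TTT$ from $z$ to $z'$ meets, in order, all the sets $g^sZ$ with $\ind(z)<s\le\ind(z')$.

In particular, a light short path in $\TTT$ from $z$ to $gz$ contains one from $z$ to $g^{\ind(z)+1}Z$. Any two points of $Z$ are joined by a thin short path in $\TTT$, by Lemma \ref{short}. This proves (1), with $a=\ind(x)-\ind(y)$ and with a path in $\TTT$. If $|a|$ did not tend to infinity, then a light short path would join $x$ to $y$, contrary to Lemma \ref{lower}.

{\bf Proof of (2) and (3)}. Going from $y$ to $x$ and then to $g^ay$, we get a short path $\beta\subset\TTT$ of cost at most $(w+o(1))M$. It meets $|a|$ consecutive translates of $Z$. These translates are short, and $\beta$ is at bounded distance from $o$. This gives (2).

Let $1\le b\le|a|/(2N)$. The path $\beta$ meets in order $N+1$ translates of $Z$ spaced by $g^b$. So one of its subpaths joins a translate of $Z$ to its image under $g^b$, at cost at most $(w/N+o(1))M$. Translate this subpath so that it joins $g^{\ind(z)+1}Z$ to $g^{\ind(z)+1+b}Z$. Then connect it to $z$ and to $g^bz$ by light short paths as above. The case $b\le0$ follows by translation.
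\end{proof}

\begin{proposition}\label{none}
There is no minimal counterexample.
\end{proposition}

\begin{proof}
Choose $\g\in\G_0$ for which $|a(\g)|$ is largest, and write $a=a(\g)$. Let $\g_1,\dots,\g_m$ be the components of $f^{-p}(\G_0)$ homotopic to $\g$, ordered from the side of $R$ to the side of $R'$. Let $d_t$ be the degree of $f^p$ on $\g_t$. Then $\sum_t1/d_t<1/(4N)$.

Let $\ell_t$ be the $g$-invariant lift of $\g_t$. Choose $\phi_t\in\Psi_p$ mapping the chosen line over $f^p(\g_t)$ onto $\ell_t$. It sends the centers of the two adjacent regions to points $u_t$ and $v_t$, with $u_t$ on the side of $R$. These points lie in $\Om_{i+2}(o)$ by (W1) and (W2).

Take the path of Lemma \ref{twist}(1) for the curve $f^p(\g_t)$. Use Lemma \ref{centers} to change its exponent to a nearby multiple of $d_t$, and apply $\phi_t$. By \eqref{pull}, we obtain a light short path from $u_t$ to $g^{b_t}v_t$, with $|b_t|\le|a|/d_t+1$.

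The points $v_t$ and $u_{t+1}$ lie in the same component of the complement of the lifted preimage curves. So the branches $\phi_t$ and $\phi_{t+1}$ differ by a deck transformation which identifies the two regions mapped into this component. By Lemma \ref{centers}, a light short path joins $v_t$ to $u_{t+1}$.

Translate these $2m-1$ paths by powers of $g$ and concatenate them. We get a light path from $u_1$ to $g^bv_m$, where $b=\sum_tb_t$. For large $k$,
$$
\sum_t|b_t|\le\frac{|a|}{4N}+m\le\frac{|a|}{2N}.
$$
Each piece lies within bounded $\delta^*$-distance of a point $g^so$ with $|s|\le|a|/(2N)$. By Lemma \ref{twist}(2), the whole path is short, with a bound independent of $m$.

Pulling back a light path from Lemma \ref{centers} joins $v_m$ to $gv_m$ in $\Om_{i+2}(o)\subset\TTT$. So Lemma \ref{twist}(3) applies to $z=v_m$. Altogether, $u_1$ is joined to $v_m$ by a short path of cost at most $(w/N+o(1))M$. This path lies in $\Om_{i+J}(o)$ for some $J\ge2$ independent of $N$.

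Since $\g_1$ is outermost, the component of $f^{-p}(X\sm\G_0)$ under $u_1$ carries a non-cyclic subgroup of $G$. This subgroup lies in $G_R$, because $\G_0$ is pre-stable. Pulling back the paths of Lemma \ref{centers}, we see that each of its elements moves $u_1$ by a light path in $\Om_{i+2}(o)$, and that $u_1$ is at finite distance from the cusps. The same holds for $v_m$ and $G_{R'}$.

Lemma \ref{lower} now gives $w_J(\g)\le w/N$. But $w_J$ is positive on the finite set $\G_0$, the integer $J$ does not depend on $N$, and $N$ is arbitrary. This is a contradiction.
\end{proof}

\section{Wandering continua}

\noindent{\it Proof of Theorem \ref{main}}. If $K$ is not always full, then (1) holds by (K1). If $K$ is always full, then $f$ is a $(2,2,2,2)$-map by Proposition \ref{none}, and (2) holds by (K2). In the second case all forward images of $K$ are arcs, so the two cases exclude each other. \qed

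\vskip 0.24cm
\noindent{\it Proof of Corollary \ref{iff}}. In both cases of Theorem \ref{main} the map has a Cantor multicurve; in case (2) this is part of (K2). The converse is contained in (K1).

In case (2), $K$ is an arc. In case (1), $f^n(K)$ is a Jordan curve disjoint from $P$ for some $n$. The components of its preimage under $f^n$ are Jordan curves, and $K$ is a subcontinuum of one of them. \qed

\end{document}
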